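# Yau's nodal estimate for sublinear and singular Lane–Emden equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $-\Delta_g u=\lambda|u|^{q-2}u$ with $\|u\|_{L^q}=1$ and $0<q<2$ on a closed $n$-manifold with a Lipschitz metric. We prove that the nodal set has finite $(n-1)$-dimensional measure, bounded below by $c\sqrt\lambda$. We prove the matching upper bound $C\sqrt\lambda$ in every dimension when $q\le1$, in dimension three when $q\le5/3$, and on surfaces for every $q<2$. These estimates follow from a local theorem: the nodal measure of a bounded solution is determined by its amplitude.

## 1. Introduction

Fix $n\ge2$, $0<q<2$ and $\lambda_\pm>0$. Put
$$F(t)=\tfrac1q\big(\lambda_+(t^+)^q+\lambda_-(t^-)^q\big),\qquad f(t)=F'(t)\ \ (t\neq0),\qquad f(0)=0 .$$
We study
$$-\Delta_g u=f(u)\tag{1}$$
on a manifold with a locally Lipschitz metric $g$. The equation is sublinear for $q>1$ and singular for $q<1$. For $q=1$ it is the unstable two-phase membrane problem. Write
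$$Z(u)=\{u=0\},\qquad \Sigma(u)=\{u=|\nabla u|=0\}.$$

For $q\ge1$, *solution* means weak solution. For $q<1$, it means a function that belongs to $C^{1,\alpha}_{\rm loc}$ for all $\alpha<q/(2-q)$, solves (1) in $\{u\ne0\}$, and is stationary under domain variations (identity (3) below). This is the class used in [ST2, §4]. It contains the "good solutions" of that paper.

### Previous results

Unique continuation for sublinear equations is due to Soave–Weth [SW] and Rüland [R]. For the Euclidean metric, Soave and Terracini proved that nontrivial solutions vanish to order at most $2/(2-q)$ and that $\dim\Sigma(u)\le n-2$. See [ST1] for $q\geq 1$ and [ST2] for $q<1$. Related equations are treated in [STo], and [FMP] contains a recent account of the case $q=1$.

Soave and Terracini also raised the question of estimating $\mathcal H^{n-1}(Z(u))$. Their answer was negative: there is no bound in terms of the vanishing order or of the natural Almgren frequency [ST1, Theorem 1.10]. To my knowledge no substitute has been found, and even local finiteness of this measure was not known in general.

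For $q=2$ the corresponding problem is Yau's conjecture, $\mathcal H^{n-1}(Z(u))\asymp\sqrt\lambda$ for Laplace eigenfunctions. Donnelly–Fefferman [DF] proved it for analytic metrics. For smooth metrics, Logunov [L] proved the lower bound and a polynomial upper bound. Recent preprints [O] prove the sharp upper bound on smooth surfaces and give smooth counterexamples in dimensions three and four.

### New results

Set
$$K=\frac{2+q}{2-q},\qquad P_n(s)=(1-s)\Big(1+\frac{Ks}{n-1}\Big)^{n-1}.$$
Call $(n,q)$ *admissible* if
$$J_n:=K-\int_0^1s^{-1-1/K}\big(P_n(s)-1\big)\,ds>0.\tag{2}$$
We show in §9 that this holds in each of the following cases:

- $n$ arbitrary and $0<q\le1$;
- $n=3$ and $0<q\le5/3$;
- $n=2$ and $0<q<2$.

**Theorem A.** Let $\Omega$ be a connected $n$-manifold without boundary, with a locally Lipschitz metric. Let $U\Subset\Omega$ be open and nonempty. Let $u\not\equiv0$ solve (1) in $\Omega$ with $|u|\le M$, and put
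$$\Lambda=\|u\|_{L^q(U)}^{-(2-q)/2}.$$
The following hold, with positive constants depending only on $\Omega,g,U,M,q,\lambda_\pm$.

(a) For every $q$, the measure $\mathcal H^{n-1}(Z(u)\cap U)$ is finite, and it is uniformly bounded when $\Lambda$ is bounded. Moreover,
$$\mathcal H^{n-1}(Z(u)\cap U)\ge c\Lambda-C .$$

(b) If $(n,q)$ is admissible, then
$$\mathcal H^{n-1}(Z(u)\cap U)\le C\Lambda .$$

(c) For every $q$ and every $U'\Subset\Omega$,
$$\int_{U'}\big(|\nabla u|^2+|u|^q\big)\le C(U')\int_U|u|^q .$$

Part (c) is a Lipschitz stability estimate for unique continuation. Its analogue for harmonic functions is false.

**Theorem B.** Let $\Omega$ be a closed connected $n$-manifold with a Lipschitz metric. Let $-\Delta_gu=\lambda f(u)$ with $\lambda>0$ and $\|u\|_{L^q}=1$. Then $c\sqrt\lambda\le\mathcal H^{n-1}(Z(u))<\infty$. If $(n,q)$ is admissible, then
$$c\sqrt\lambda\le\mathcal H^{n-1}(Z(u))\le C\sqrt\lambda .$$
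The constants depend only on $\Omega,g,q,\lambda_\pm$.

Theorem B extends to Dirichlet and Neumann problems; see §8. The sharp upper bound covers the whole range of [ST2]. I do not know whether it holds for non-admissible pairs, which occur only when $n\ge3$ and $q>1$.

### The method

Put
$$\gamma=\frac2{2-q},\qquad \kappa=\frac{2-q}{2q},\qquad e=|\nabla u|^2+F(u).$$
Then $1/\kappa=q\gamma=2\gamma-2$ and $K=1+1/\kappa$.

A small solution oscillates with local wavelength $w^\kappa$, where $w$ is a local average of $|\nabla u|^2$. Its nodal measure is therefore governed by $\int w^{-\kappa}$.

After averaging, the stress–energy tensor is approximately $w(\kappa I+\nu)$, with $\nu\ge0$ and $\operatorname{tr}\nu=1$. This matrix is uniformly elliptic because $q<2$. Hence $w$ is an adjoint solution of a uniformly elliptic operator in nondivergence form.

The bound on $\int w^{-\kappa}$ is then dual to a $W^{2,\varepsilon}$ estimate with $\varepsilon=1/K$. We reach this exponent by adapting a method of Nascimento and Teixeira [NT].

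## 2. Preliminaries

Besides standard elliptic theory, we use two published results.

**(K)** A $C^1$ function that is harmonic outside its zero set is harmonic (Král [K]).

**(ST)** A nontrivial solution of (1) in a Euclidean ball satisfies $\dim_{\mathcal H}\Sigma(u)\le n-2$ ([ST1, Theorem 1.7]; [ST2, Theorem 1.7 and §4]). The same fact is classical for harmonic functions.

In coordinates, balls, gradients and measures are Euclidean. We call $g$ *$\eta$-flat* if $|g-I|\le\eta$ and $|Dg|\le\eta$, always with $\eta\le1/10$. Unless stated otherwise, constants depend only on $n,q,\lambda_\pm$.

### Identities and scaling

Let $\omega=\sqrt{\det g}$ and $A=\omega g^{-1}$. Stationarity means that
$$\int T_{ik}\,\partial_iX^k+G\cdot X=0\tag{3}$$
for all compactly supported Lipschitz fields $X$, where
$$T=A\nabla u\otimes\nabla u-\big(\tfrac12A\nabla u\cdot\nabla u-\omega F(u)\big)I,\qquad G_k=F(u)\,\partial_k\omega-\tfrac12\partial_kA\,\nabla u\cdot\nabla u .$$
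For $q\ge1$, solutions lie in $W^{2,p}_{\rm loc}$ for all finite $p$, and (3) follows by multiplying the equation by $X\cdot\nabla u$.

Test the equation with $\psi\,(|u|-t)^+\operatorname{sgn}u$ and let $t\downarrow0$. For every $q$ this gives
$$N:=A\nabla u\cdot\nabla u-q\omega F(u)=\operatorname{div}(uA\nabla u)\tag{4}$$
in distributions. If $g$ is $\eta$-flat, then $|G|\le C\eta e$ and
$$T=\nabla u\otimes\nabla u+\kappa|\nabla u|^2I-\tfrac1qN\,I+O(\eta e).\tag{5}$$

The function $u_{x,r}(y)=r^{-\gamma}u(x+ry)$ solves (1) for the metric $g(x+ry)$. This rescaling preserves $\eta$-flatness if $r\le1$. Define
$$E(x,r)=\int_{B_r(x)}e,\qquad \Theta(x,r)=r^{-n-1/\kappa}E(x,r),\qquad E(r)=E(0,r).$$
Then $\Theta(x,r)$ is the energy $E(1)$ of $u_{x,r}$. By Poincaré's inequality, a bound on $E(1)$ gives a bound in $H^1(B_1)$.

### Compactness

The next proof follows the blow-up argument of [ST2]. Put $\bar q=\min(q,1)$.

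**Lemma 1.** Let $g$ be $\eta$-flat on $B_1$ and let $0<\alpha<\bar q/(2-\bar q)$. Suppose that $u\in C^{1,\alpha}_{\rm loc}(B_1)$, that $\|u\|_{L^2}\le M$, and that $|\Delta_gu|\le M(1+|u|^{q-1})$ in $\{u\neq0\}$. Then $\|u\|_{C^{1,\alpha}(B_{1/2})}\le C(M,\alpha)$.

*Proof.* The local maximum principle for $(|u|-1)^+$ bounds $u$ on $B_{3/4}$. Hence, in that ball,
$$|\Delta_gu|\le C|u|^{\bar q-1}\quad\text{on }\{u\ne0\}.$$
This condition is preserved by $u\mapsto u(x+r\,\cdot)/r$ for $r\le1$.

We claim that for every $\epsilon>0$, functions in $C^{1,\alpha}(\overline B_1)$ satisfying this condition obey
$$[\nabla u]_{\alpha,B_{1/2}}\le\epsilon[\nabla u]_{\alpha,B_1}+C_\epsilon\big(1+\|\nabla u\|_{L^\infty(B_1)}\big).$$
The lemma follows from the claim by scaling, interpolation and Simon's absorption lemma [S].

Suppose the claim fails. Then there are $u_j$ with $L_j=[\nabla u_j]_{\alpha,B_1}\ge j(1+\|\nabla u_j\|_\infty)$, and points $x_j,y_j\in B_{1/2}$ with
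$$|\nabla u_j(x_j)-\nabla u_j(y_j)|\ge\epsilon L_jr_j^\alpha,\qquad r_j=|x_j-y_j|.$$
In particular $r_j\to0$. Write
$$\frac{u_j(x_j+r_jy)}{L_jr_j^{1+\alpha}}=\ell_j(y)+v_j(y),$$
with $\ell_j$ affine and $v_j(0)=|\nabla v_j(0)|=0$. Along a subsequence, $v_j\to v$ in $C^1_{\rm loc}(\mathbb R^n)$, where $[\nabla v]_\alpha\le1$ and $\nabla v$ is not constant. The rescaled metrics $g_j$ converge to a constant metric.

Locally, $\Delta_{g_j}\ell_j=O(r_j|\nabla\ell_j|)\to0$. Since $(1+\alpha)(2-\bar q)<2$, we also have
$$|\Delta_{g_j}(\ell_j+v_j)|\le o(1)\,|\ell_j+v_j|^{\bar q-1}$$
off the zero set of $\ell_j+v_j$.

If a subsequence of $\ell_j$ converges to $\ell$, then $\ell+v$ is harmonic off its zero set, hence harmonic by (K). Otherwise, along a subsequence, $|\ell_j|\to\infty$ locally uniformly off at most one hyperplane. Then $v$ is $C^1$ and harmonic off that hyperplane, hence harmonic. Both cases contradict Liouville's theorem. ∎

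Consequently, consider an $L^2$-bounded sequence of solutions for $\eta$-flat metrics and nonlinearities $\sigma_jf$, with $\sigma_j\to\sigma\geq0$. It has a subsequence converging in $C^1_{\rm loc}$, along which the metrics converge uniformly.

If $\sigma>0$, the limit is a solution for $\sigma f$. Indeed, (3) passes to the limit by weak-$*$ convergence of the derivatives of the metrics. For $q=1$ we also use that the limit is in $W^{2,p}_{\rm loc}$, so its Laplacian vanishes a.e. on its zero set.

If $\sigma=0$ and the limit metric is Euclidean, the limit is harmonic by (K).

## 3. Small solutions are doubling

Let $\frac12\le r\le1$ and $E(r)\le1$. Then $\|u\|_{L^q(B_r)}\le CE(r)^{1/q}$. Sobolev's inequality gives $\|u\|_{L^p(B_r)}\le CE(r)^{1/2}$ for some $p>2$. Since $q<2$, interpolation yields $\theta>0$ such that
$$\int_{B_r}u^2\le CE(r)^{1+\theta}.\tag{6}$$
Combining this with (4) and rescaling, we obtain
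$$\Big|\int\psi N\Big|\le Cr\|\nabla\psi\|_\infty\,\Theta(x,r)^{\theta/2}E(x,r)\tag{7}$$
whenever $\Theta(x,r)\le1$ and $\psi$ is Lipschitz and supported in $\overline B_r(x)$.

**Lemma 2.** There is $\eta_0>0$ with the following property. For each $\tau\in(0,\frac14]$ there are $\delta_\tau,C_\tau>0$ such that, if $g$ is $\eta_0$-flat on $B_1$ and $u$ is a solution with $E(1)\le\delta_\tau$, then
$$E(\tfrac12)\le C_\tau\min\Big\{\int_{B_\tau}|\nabla u|^2,\ \int_{B_\tau}F(u)\Big\}.$$

*Proof.* We begin with the barrier argument used to prove doubling for adjoint solutions [FS]. Let $\frac12\le r<s\le1$ and $\zeta=(s^2-|x|^2)^+$. For $m\ge4$,
$$\big(\nabla u\otimes\nabla u+\kappa|\nabla u|^2I\big):D^2\zeta^m\ge|\nabla u|^2\zeta^{m-2}\big(4\kappa m(m-1)|x|^2-2m(1+n\kappa)\big).$$
Fix $m$ so that the last bracket is at least $1$ for $|x|\ge\frac14$.

Take $X=\nabla\zeta^m$ in (3), and use (5) and (4). This gives
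$$\int|\nabla u|^2\zeta^{m-2}\le CE(\tfrac14)+C\eta_0\int e\,\zeta^{m-2}+C\int|u||\nabla u|\zeta^{m-3}.$$
Testing (4) with $\zeta^{m-2}$ gives
$$\int F(u)\zeta^{m-2}\le C\int|\nabla u|^2\zeta^{m-2}+C\int|u||\nabla u|\zeta^{m-3}.$$
For small $\eta_0$, Young's inequality and (6) now imply
$$E(r)\le C(s-r)^{-m}\big(E(\tfrac14)+E(s)^{1+\theta}\big).\tag{8}$$

Suppose first that $E(\frac14)\le E(\frac34)^{1+\theta}$. By (8), the numbers $b_j=E(\frac34+2^{-j-2})$ satisfy $b_{j+1}\le C^{j+1}b_j^{1+\theta}$. If $b_0=E(1)$ is small, then $b_j\to0$, so $E(\frac34)=0$. In the opposite case, apply (8) with $r=\frac12$ and $s=\frac34$. Either way,
$$E(\tfrac12)\le CE(\tfrac14).$$

For small $\delta_\tau$ we can repeat this at finitely many smaller scales, obtaining $E(\frac12)\le C_\tau E(\tau/2)$. Let $\psi$ be a cutoff supported in $B_\tau$ and equal to $1$ on $B_{\tau/2}$. By (7),
$$\Big|\int\psi N\Big|\le C_\tau\delta_\tau^{\theta/2}\int\psi e .$$
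After decreasing $\delta_\tau$, the definition of $N$ shows that $\int\psi|\nabla u|^2$ and $\int\psi F(u)$ are both comparable to $\int\psi e$. Since $\int\psi e\ge E(\tau/2)$, the lemma follows. ∎

## 4. The Weiss energy

We need a version for Lipschitz metrics of the Weiss-type formula used in [ST1, ST2]. The treatment of the coefficients is in the spirit of Garofalo–Lin [GL].

Let $g$ be $\eta_0$-flat on $B_2$, and let $x\in\overline B_{3/2}$. Use the *normalized coordinates* $y\mapsto x+g(x)^{-1/2}y$, in which $A=I+O(|y|)$. Put
$$\mu=\frac{Ay\cdot y}{|y|^2},\qquad \xi=\frac{Ay}{\mu}.$$
Then $\xi\cdot y=|y|^2$ and $D\xi=I+O(|y|)$. In these coordinates define
$$d=r^{2-n-2\gamma}\!\int_{B_r}\!A\nabla u\cdot\nabla u,\qquad\phi=r^{2-n-2\gamma}\!\int_{B_r}\!\omega F(u),\qquad h=r^{1-n-2\gamma}\!\int_{\partial B_r}\!\mu u^2,$$
and
$$V(x,r)=d-2\phi-\gamma h+Lrh .$$

**Lemma 3.** There are constants $L,r_1>0$ such that, for every solution in $B_2$ and every $x\in\overline B_{3/2}$:

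(i) if $0<r\le s\le r_1$ and $V(x,s)<0$, then $V(x,r)\le\frac12V(x,s)$;

(ii) if $u\not\equiv0$ in $B_{3/2}$, then $V(x,s)<0$ for some $s\le r_1$.

In particular, a nontrivial solution on a connected manifold cannot vanish on a nonempty open set.

*Proof.* Put $W=d-2\phi-\gamma h$. By (4),
$$p:=W+(2-q)\phi=r^{1-n-2\gamma}\int_{\partial B_r}\mu u\,(\xi\cdot\nabla u-\gamma u).$$
Hence $p^2\le Qh$, where
$$Q=r^{1-n-2\gamma}\int_{\partial B_r}\mu\,(\xi\cdot\nabla u-\gamma u)^2 .$$
Differentiating the identity $r\int_{\partial B_r}\mu u^2=\int_{B_r}\operatorname{div}(u^2Ay)$ gives
$$rh'=2p+O(r)h.\tag{9}$$
Use (3) with $\xi$ times radial cutoffs approximating $\mathbf 1_{B_r}$. This gives
$$r(d-2\phi)'=2r^{1-n-2\gamma}\int_{\partial B_r}\mu(\xi\cdot\nabla u)^2-2\gamma(d-q\phi)+O(r)(d+\phi).$$
Since $d+\phi\le C(|W|+|p|+h)$, these identities imply
$$rW'\ge2Q-C_1r\,(|W|+Q+h).$$
Take $L=C_1+1$, and use (9) together with $2Lr|p|\le Q+L^2r^2h$. For small $r_1$ we get
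$$V'\ge-C_1|V|\quad\text{on }(0,r_1].\tag{10}$$
Decrease $r_1$ so that $e^{-C_1r_1}\ge\frac12$ and $Lr_1\le\gamma$. Then (i) follows.

Next suppose that $V(x,\cdot)\ge0$ on $(0,r_1]$. We show that $u$ vanishes near $x$. By (10), $V$ is bounded. By (9),
$$rh'\ge2(2-q)\phi-Crh .$$
Thus $h$ is bounded and $\int_0^{r_1}\phi\,dr/r<\infty$.

Choose $r_j\to0$ with $\phi(r_j)\to0$. Then $d(r_j)$ is bounded. By Lemma 1, the rescalings at radius $r_j$ tend to zero in $C^1_{\rm loc}(B_1)$. Hence the rescalings at radius $r_j/2$ have $E(1)\to0$.

For these last rescalings, take $\psi=(\frac12-|y|)^+$. Lemma 2 and (7) give
$$\int_0^{1/2}\!\!\int_{B_r}\big(A\nabla u\cdot\nabla u-2\omega F\big)\,dy\,dr=\int\psi\big(N-(2-q)\omega F\big)\le(o(1)-c)\,E(\tfrac12).$$
The left side is nonnegative, because $d-2\phi\ge V\ge0$. So $E(\frac12)=0$ for large $j$, and $u$ vanishes near $x$.

Therefore $\overline B_{3/2}$ is covered by the two relatively open sets
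$$\{x:\ V(x,s)<0\text{ for some }s\le r_1\},\qquad\{x:\ u\equiv0\text{ near }x\}.$$
They are disjoint by (i). Connectedness proves (ii) and unique continuation. ∎

**Proof of Theorem A(c).** Suppose that $|u_j|\le M$ and $\int_{U'}e_j>j\int_UF(u_j)$, where $e_j$ is the energy density of $u_j$. By Lemma 1, a subsequence converges in $C^1_{\rm loc}(\Omega)$ to a solution that vanishes on $U$. By Lemma 3, the limit is zero.

After a fixed rescaling, each point of $\Omega$ is the center of a chart $B_2$ in which $g$ is $\eta_0$-flat. For each fixed ball $B_\tau(x)\subset B_{1/4}$ and all large $j$, Lemma 2 gives
$$\int_{B_{1/4}}e_j\le C\int_{B_\tau(x)}F(u_j).$$
Cover $\overline{U'}$ by finitely many such sets $B_{1/4}$, and join each to $U$ by a finite chain of overlapping ones. We obtain $\int_{U'}e_j\le C\int_UF(u_j)$ for large $j$, a contradiction. ∎

## 5. Solutions of unit size

**Proposition 4.** Let $g$ be $\eta_0$-flat on $B_2$. Let $u$ be a solution with $E(1)\ge1/M$ and $E(2)\le M$. Then
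$$\mathcal H^{n-1}(Z(u)\cap B_1)\le C(M),\qquad\mathcal H^{n-1}(\Sigma(u)\cap B_1)=0.$$

*Proof.* We use the covering iteration of Han–Lin [HL].

*Claim.* There are $r_2\le\frac14$ and $C$, depending on $M$, with the following property. For $x\in\overline B_{3/2}$ and $r\le r_2$, the set $\Sigma(u)\cap\overline B_r(x)$ is covered by finitely many balls $B_{s_i}(z_i)$, with $z_i\in\overline B_r(x)$, such that
$$\sum s_i^{n-1}\le(r/2)^{n-1},\qquad\mathcal H^{n-1}\Big(Z(u)\cap\overline B_r(x)\setminus\bigcup B_{s_i}(z_i)\Big)\le Cr^{n-1}.$$

Suppose this fails with $C=j$ for some $u_j,g_j,x_j$ and $r_j\to0$. Along a subsequence, $x_j\to x$ and $u_j$ converges in $C^1_{\rm loc}(B_2)$ to a solution with $E(1)\ge1/M$.

Apply Lemma 3(ii) to the limit, and then Lemma 3(i) to $u_j$. We find $c>0$ such that, for large $j$, the quantities associated with $u_j$ at center $x_j$ and radius $4r_j$ satisfy
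$$d+c\le2\phi+\gamma h.\tag{11}$$
Let $m_j^2=d+h$. Since $\phi\le Cm_j^q$, inequality (11) gives $m_j\ge c'>0$.

Let $v_j$ be the rescaling of $u_j$ at radius $4r_j$, in normalized coordinates, divided by $m_j$. These functions are bounded in $H^1(B_1)$. They solve the equation with nonlinearity $m_j^{q-2}f$, and the coefficient $m_j^{q-2}$ is bounded. Dividing (11) by $m_j^2$ gives
$$1\le C\int_{B_1}|v_j|^q+C\int_{\partial B_1}v_j^2 .$$
A subsequence converges weakly in $H^1(B_1)$ and strongly in $C^1_{\rm loc}(B_1)$. The limit is nonzero, by compactness of the Sobolev embedding and of the trace. It is either harmonic or a Euclidean solution for some $\sigma f$ with $\sigma>0$. By (ST), its singular set is $\mathcal H^{n-1}$-null.

Undo the linear change of coordinates. Constant multiples of $u_j(x_j+r_j\,\cdot)$ then converge in $C^1(\overline B_2)$ to a function $v$ with $\mathcal H^{n-1}(\Sigma(v))=0$.

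Cover the compact set $\Sigma(v)\cap\overline B_1$ by finitely many open balls centered on it, with $\sum s_i^{n-1}\le2^{1-n}$. Cover the rest of $\overline B_1$ by finitely many cubes, on each of which $v$ or one of its partial derivatives is bounded away from zero. For large $j$, the rescaled nodal set in each cube has no singular points and has uniformly bounded area, by the implicit function theorem. This contradiction proves the claim.

Now start with $x\in\overline B_1$ and $r=r_2$, and apply the claim repeatedly to the exceptional balls. The radii at least halve at each step, so all centers stay in $\overline B_{3/2}$.

The balls of generation $k$ satisfy $\sum s_i^{n-1}\le2^{-k}r_2^{n-1}$. Thus the parts of $Z(u)$ discarded along the way have total measure at most $2Cr_2^{n-1}$. The points that lie in an exceptional ball of every generation form an $\mathcal H^{n-1}$-null set, which contains $\Sigma(u)\cap\overline B_{r_2}(x)$. A finite covering of $B_1$ completes the proof. ∎

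**Lemma 5.** Let $u$ be a nontrivial solution on a connected manifold, with no regular zero in an open set $O$. Then
$$\int\frac{f(u)}u\,\psi^2\,dV_g\le\int|\nabla\psi|_g^2\,dV_g\qquad\text{for all }\psi\in C_c^1(O).$$
Consequently, a nontrivial solution has a regular zero in each of the following situations:

- it is defined on a closed connected manifold;
- it is defined on $B_1$, the metric is $\eta_0$-flat, and $E(1)$ is sufficiently small.

*Proof.* By Proposition 4, the compact set $Z(u)\cap\operatorname{supp}\psi$ is $\mathcal H^{n-1}$-null. Hence there are Lipschitz cutoffs $0\le\chi_k\le1$ that vanish near it, with $\chi_k\to1$ a.e. and $\int|\nabla\chi_k|\to0$.

Test the equation with $\chi_k\psi^2\operatorname{sgn}(u)/(|u|+t)$ and complete the square. Letting $k\to\infty$ and then $t\downarrow0$ proves the inequality.

On a closed manifold, $\psi=1$ gives a contradiction. On $B_1$, the inequality gives $\int_{B_{1/2}}|u|^{q-2}\le C$. Jensen's inequality then gives $\int_{B_{1/2}}|u|^q\ge c$, so $E(1)$ cannot be small. ∎

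We shall also use the following observation. If $u_j\to u$ locally uniformly and $u$ has a regular zero in an open set $O$, then
$$\liminf_j\mathcal H^{n-1}(Z(u_j)\cap O)>0.\tag{12}$$
Indeed, in a small fixed cylinder around that zero, every segment parallel to the axis contains a zero of $u_j$ for large $j$.

## 6. Negative powers of adjoint solutions

**Proposition 6.** Let $(n,q)$ be admissible. There are $\eta_1,C>0$ with the following property. Let $\mathcal Lv=a:D^2v+b\cdot\nabla v$ have smooth coefficients on $B_8$, with $a$ symmetric. Suppose that at each point
$$|a-\kappa I-\nu|\le\eta_1,\qquad |b|\le\eta_1,$$
for some symmetric $\nu\ge0$ with $\operatorname{tr}\nu=1$. If $w>0$ is smooth and $\int w\,\mathcal Lv=0$ for all $v\in C_c^\infty(B_8)$, then
$$\int_{B_2}w^{-\kappa}\le C\Big(\int_{B_2}w\Big)^{-\kappa}.$$

The proof integrates the area formula for contact sets over all openings before optimizing in the Hessian. This idea, and the polynomial $P_n$, are due to Nascimento–Teixeira [NT], building on Mooney [M]. For our operators, only the kernel corresponding to one negative eigenvalue is needed. This is what makes a range of $q$ independent of the dimension possible.

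*Proof.* Put $\varepsilon=1/K=\kappa/(1+\kappa)\in(0,1)$.

**Step 1: a matrix inequality.** For symmetric $H$ define the polynomial
$$J(H)=\frac1\varepsilon+\int_0^1s^{-1-\varepsilon}\big(1-\det(I+sH)\big)\,ds .$$
We claim that $J>0$ on the compact set
$$\mathcal C=\{H\ge-I:\ \kappa\operatorname{tr}H+\lambda_{\min}(H)\le0\}.$$

For $H\in\mathcal C$, write $\lambda_{\min}(H)=-\sigma$, where $0\le\sigma\le1$. If $\sigma=0$, then $H=0$ and $J(H)=1/\varepsilon$.

If $\sigma>0$, the other eigenvalues have sum at most $K\sigma$. The arithmetic–geometric mean inequality gives $\det(I+sH)\le P_n(\sigma s)$ for $0\le s\le1$. Hence
$$J(H)\ge\sigma^\varepsilon\Big(J_n+\int_\sigma^1s^{-1-\varepsilon}P_n(s)\,ds\Big)>0 .$$

**Step 2: the dual problem.** Let $0\le\varphi\in C_c^\infty(B_{5/2})$ with $\varphi\not\equiv0$. Solve
$$\mathcal Lv=-\varphi\ \text{ in }B_7,\qquad v=0\ \text{ on }\partial B_7 .$$
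Then $v$ is smooth on $\overline B_7$ and positive inside. Put $m=\max_{\partial B_3}v$.

The Krylov–Safonov Harnack inequality gives $v\ge cm$ on $\partial B_3$, and hence on $B_3$. For small $\eta_1$, the function $\psi_0=49-|x|^2$ satisfies $\mathcal L\psi_0\le-1$. For large $p$, the function $|x|^{-p}-7^{-p}$ is a subsolution in $B_7\setminus B_3$. By comparison,
$$v\ge cm\psi_0\ \text{ in }B_7,\qquad v\le m\psi_0\ \text{ in }B_7\setminus B_3.\tag{13}$$

The function $\psi=v-cm\psi_0$ is nonnegative and vanishes on $\partial B_7$. Green's formula, with outer normal $\mathbf n$, gives
$$\int_{B_7}w\,\mathcal L\psi=\int_{\partial B_7}w\,a\nabla\psi\cdot\mathbf n\le0 .$$
Since $\mathcal L\psi\ge cm-\varphi$, it follows that
$$m\int_{B_7}w\le C\int w\varphi.\tag{14}$$

**Step 3: we prove that $\int\varphi^\varepsilon\le Cm^\varepsilon$.** By homogeneity assume $m=1$. For $x\in B_7$, let $\beta(x)$ be the least $t\geq 0$ such that
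$$v(z)\ge v(x)+\nabla v(x)\cdot(z-x)-\tfrac t2|z-x|^2\qquad\text{for all }z\in\overline B_7 .$$
The function $\beta$ is bounded and lower semicontinuous. Choosing $z\in\partial B_7$ in the direction of $\nabla v(x)$ (any direction if the gradient vanishes) shows that $\beta>0$ and $|\nabla v|\le7\beta$.

The matrix $H=D^2v/\beta$ satisfies $H\ge-I$ and $a:H\le7\eta_1$. Uniform ellipticity gives $|H|\le C$. Hence $\varphi\le C\beta$, and
$$\kappa\operatorname{tr}H+\lambda_{\min}(H)\le(\kappa I+\nu):H\le C\eta_1 .$$
By Step 1 and compactness, $J(H)\ge c>0$ if $\eta_1$ is small.

Let $t\ge1$ and $|y|<7-28/t$. On $\partial B_7$, the function $v(x)+\frac t2|x-y|^2$ is at least $\frac t2(7-|y|)^2$. It takes a smaller value inside $B_7$:

- if $|y|\ge3$, take $x=y$ and use (13);
- if $|y|<3$, take a point $x\in\partial B_3$ nearest to $y$.

So its minimum is attained at an interior point $x$. At that point $\beta(x)\le t$ and $y=x+\nabla v(x)/t$. The area formula gives
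$$\int_{B_7}\Big(1-\mathbf 1_{\{\beta\le t\}}\det\big(I+t^{-1}D^2v\big)\Big)dx\le C\min(1,1/t).\tag{15}$$
This also holds for $0<t<1$, because the determinant is nonnegative on $\{\beta\le t\}$.

Multiply (15) by $t^{\varepsilon-1}$ and integrate over $t\in(0,\infty)$. Fubini's theorem applies, since the integrand in (15) is bounded in absolute value by $C\min(1,\beta/t)$. The substitution $s=\beta/t$ yields
$$\int_{B_7}\beta^\varepsilon J(H)\,dx\le C .$$
Since $J(H)\ge c$ and $\varphi\le C\beta$, Step 3 is proved.

**Step 4: conclusion.** Let $0\le\zeta\le1$ be a smooth cutoff supported in $B_{5/2}$ and equal to $1$ on $B_2$. Take $\varphi=\zeta w^{-1-\kappa}$ and put $Y=\int\zeta w^{-\kappa}$. Step 3 and (14) give
$$Y\le\int\varphi^\varepsilon\le CY^\varepsilon\Big(\int_{B_2}w\Big)^{-\varepsilon}.$$
Since $\varepsilon/(1-\varepsilon)=\kappa$, the proposition follows. ∎

## 7. The nodal set of a small solution

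**Proposition 7.** There are $\eta,\delta_*>0$ with the following property. Let $g$ be $\eta$-flat on $B_{20}$, and let $u\not\equiv0$ be a solution with $E(20)\le\delta_*$. Then
$$\mathcal H^{n-1}(Z(u)\cap B_2)\ge cE(2)^{-\kappa}.$$
If $(n,q)$ is admissible, then also
$$\mathcal H^{n-1}(Z(u)\cap B_1)\le CE(\tfrac12)^{-\kappa}.$$

*Proof.* We shall choose $\eta\le\eta_0$ small, then $\delta>0$ small depending on $\eta$, and finally $\delta_*<10^{-n-1/\kappa}\delta$.

**Step 1: balls at the scale of the wavelength.** Call $B_r(y)$ *heavy* if $y\in\overline B_{10}$, $0<r\le1$ and $\Theta(y,r)\ge\delta$. By the choice of $\delta_*$, heavy balls have radius less than $1/10$. Define
$$R(x)=\sup\big\{(r-|x-y|)^+:\ B_r(y)\text{ heavy}\big\}.$$
This function is $1$-Lipschitz, and
$$\Theta(x,r)<\delta\qquad\text{if }x\in\overline B_{10}\text{ and }R(x)<r\le1.\tag{16}$$

If $x\in B_1\setminus\Sigma(u)$, then $\Theta(x,r)\to\infty$ as $r\to0$, so $R(x)>0$. By continuity of $\Theta$, the supremum defining $R(x)$ is attained by a heavy ball $B_r(y)\ni x$. For this ball,
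$$r\le R(y)\le R(x)+|x-y|=r .$$
Thus $R(y)=r$, and (16) gives $\Theta(y,r)=\delta$.

Vitali's lemma provides disjoint balls $B^i=B_{r_i}(y_i)\subset B_2$ such that
$$R(y_i)=r_i,\qquad\Theta(y_i,r_i)=\delta,\qquad B_1\setminus\Sigma(u)\subset\bigcup_iB_{5r_i}(y_i).$$
Recall that $\Sigma(u)$ is $\mathcal H^{n-1}$-null. By (16), Proposition 4 applies uniformly to the functions $u_{y_i,5r_i}$. Therefore
$$\mathcal H^{n-1}(Z(u)\cap B_1)\le C(\delta)\sum r_i^{n-1}.\tag{17}$$

**Step 2: the lower bound.** The functions $u_{y_i,r_i}$ belong to the family of solutions on $B_2$, for $\eta_0$-flat metrics, with $E(1)=\delta$ and $E(2)\le2^{n+1/\kappa}\delta$. This family is compact in $C^1_{\rm loc}(B_2)$. For small $\delta$, each of its members has a regular zero in $B_1$, by Lemma 5. Hence (12) gives
$$\mathcal H^{n-1}(Z(u)\cap B^i)\ge c(\delta)\,r_i^{n-1}.$$

The covering property gives $\sum r_i^n\ge c$. Disjointness gives $\delta\sum r_i^{n+1/\kappa}\le E(2)$. By Hölder's inequality,
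$$c\le\sum r_i^n\le\Big(\sum r_i^{n-1}\Big)^{\frac1{1+\kappa}}\Big(\sum r_i^{n+1/\kappa}\Big)^{\frac\kappa{1+\kappa}}.$$
Thus $\sum r_i^{n-1}\ge c(\delta)E(2)^{-\kappa}$, which proves the lower bound.

**Step 3: averaging the stress–energy tensor.** Assume now that $(n,q)$ is admissible. In this step, constants are independent of $\eta$, $\delta$ and the parameter $s\in(0,\frac1{10})$.

Fix $0\le\chi\in C_c^\infty(B_1)$ with $\int\chi=1$ and $\chi\ge c$ on $B_{3/4}$. Put
$$\rho=\eta(R+s),\qquad k(z,x)=\rho(x)^{-n}\chi\Big(\frac{z-x}{\rho(x)}\Big),\qquad w(z)=\int k(z,x)|\nabla u(x)|^2dx .$$
Let $z\in B_8$. Since $\rho$ is $\eta$-Lipschitz, the function $k(z,\cdot)$ is supported in $B_{2\rho(z)}(z)$ and satisfies
$$k+\rho(z)|\nabla_xk|\le C\rho(z)^{-n},\qquad k\ge c\rho(z)^{-n}\ \text{ on }B_{\rho(z)/2}(z).$$

Applying (16) at radius $R(z)+s$ gives
$$\Theta(z,4\rho(z))\le(4\eta)^{-n-1/\kappa}\delta .$$
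Take $\delta$ small in terms of $\eta$. Lemma 2 with $\tau=\frac18$, together with (7), then gives
$$w(z)\asymp\rho(z)^{-n}E(z,2\rho(z)),\qquad\int k\,e\,dx\le Cw(z),\qquad\Big|\int k\,N\,dx\Big|\le\eta\,w(z).\tag{18}$$
The function $w$ is smooth. It is positive by (18) and unique continuation.

For $v\in C_c^\infty(B_8)$, use in (3) the compactly supported Lipschitz field
$$X(x)=\int\nabla v\big(x+\rho(x)y\big)\chi(y)\,dy .$$
Differentiate under the integral and substitute $z=x+\rho(x)y$. We obtain the exact identity
$$\int\big(S:D^2v+\widetilde G\cdot\nabla v\big)\,dz=0,$$
where
$$S_{lj}(z)=\int k(z,x)\,T_{ij}(x)\Big(\delta_{il}+\frac{z_l-x_l}{\rho(x)}\,\partial_i\rho(x)\Big)dx,\qquad\widetilde G(z)=\int k(z,x)\,G(x)\,dx .$$
Both $S$ and $\widetilde G$ are smooth in $z$, and we may replace $S$ by its symmetric part.

Put $\nu=w^{-1}\int k\,\nabla u\otimes\nabla u\,dx$. Then $\nu\ge0$ and $\operatorname{tr}\nu=1$. By (5) and (18),
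$$|S/w-\kappa I-\nu|\le C\eta,\qquad|\widetilde G/w|\le C\eta .$$
Fix $\eta$ so that $C\eta\le\eta_1$. Proposition 6 then applies with $a=S/w$ and $b=\widetilde G/w$.

Since $\int k(z,x)\,dz=1$, Lemma 2 gives
$$\int_{B_2}w\ge\int_{B_1}|\nabla u|^2\ge cE(\tfrac12).$$
Hence
$$\int_{B_2}w^{-\kappa}\le CE(\tfrac12)^{-\kappa}.\tag{19}$$

**Step 4: the upper bound.** If $r_i\ge s$, then $\rho\le3\eta r_i$ on $B^i$. By (18), for $z\in B^i$,
$$w(z)\le C\rho(z)^{1/\kappa}\,\Theta(z,2\rho(z))\le Cr_i^{1/\kappa}.$$
Therefore $r_i^{n-1}\le C\int_{B^i}w^{-\kappa}$. Summing over the disjoint balls and using (19),
$$\sum_{r_i\ge s}r_i^{n-1}\le CE(\tfrac12)^{-\kappa}.$$
Let $s\downarrow0$ and apply (17). ∎

## 8. Proofs of the theorems

**Theorem A(a) and (b).** Choose finitely many charts in which, after a fixed rescaling, $g$ is $\eta$-flat on $B_{20}$. Arrange that the balls $B_{20}$ are relatively compact in $\Omega$, that the balls $B_1$ cover $\overline U$, and that one of the balls $B_2$ lies in $U$.

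Part (c), applied in both directions, gives in each chart
$$E(\tfrac12)\asymp E(20)\asymp\int_U|u|^q=\Lambda^{-1/\kappa}.$$
If $\Lambda$ is bounded, Proposition 4 gives a uniform bound on the nodal measure. If $\Lambda\ge\Lambda_0$ for a large constant $\Lambda_0$, Proposition 7 gives the lower bound $c\Lambda$, and in the admissible case the upper bound $C\Lambda$. Finally, $|u|\le M$ implies $\Lambda\ge c$. These facts prove (a) and (b). ∎

**Theorem B.** The function $\lambda^{-1/(2-q)}u$ solves (1), and for $U=\Omega$ it has $\Lambda=\sqrt\lambda$.

We first check that the solutions of (1) on a closed manifold are uniformly bounded. By Lemma 1 it suffices to bound them in $L^2$. Suppose $\|u_j\|_{L^2}\to\infty$. By (4),
$$\int|\nabla u_j|_g^2\,dV_g=q\int F(u_j)\,dV_g .$$
Together with Lemma 1, this shows that a subsequence of $u_j/\|u_j\|_{L^2}$ converges uniformly to a nonzero constant. This contradicts Lemma 5.

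Theorem A therefore applies with a uniform $M$. It remains to prove the lower bound when $\Lambda\le\Lambda_0$, for a fixed $\Lambda_0$. Those solutions form a compact family of nontrivial solutions, so the bound follows from Lemma 5 and (12). ∎

**Boundary value problems.** Theorem B also holds on a smooth compact connected manifold with boundary, in particular on a smooth bounded Euclidean domain. It holds under Neumann conditions, and under Dirichlet conditions if $\lambda_+=\lambda_-$. In the Dirichlet case the boundary is counted as part of $Z(u)$.

Indeed, the double of the manifold has a Lipschitz metric, and even or odd reflection turns a weak solution into a weak solution on the double. For $q<1$ we consider, as in [ST2, §6], $L^2$-limits as $\epsilon\to0$ of solutions of the problems with regularized nonlinearity
$$(\lambda_+t^+-\lambda_-t^-)(\epsilon^2+t^2)^{(q-2)/2}.$$
By Lemma 1 their reflections converge in $C^{1,\alpha}$ for every $\alpha<q/(2-q)$. Thus (3) passes to the limit, and the limit is a solution on the double.

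## 9. The admissible range

The linear term $(K-1)s$ of $P_n$ contributes exactly $K$ to the integral in (2). Thus $-J_n$ is the contribution of the terms of degree at least two.

**Dimension two.** Here $J_2=K/(2-1/K)>0$ for every $q<2$.

**Dimension three.** Here
$$J_3=\frac{K^2/4}{3-1/K}-\frac{K^2/4-K}{2-1/K}.$$
This is positive exactly when $K^2-12K+4<0$. That includes $1<K\le11$, which is $0<q\le5/3$.

**All dimensions, $q\le1$.** Now $1<K\le3$. Since $P_n(s)\le(1-s)e^{Ks}$ on $[0,1]$, termwise integration gives
$$\frac{J_n}K\ge\sum_{j\ge2}a_j,\qquad a_j=\frac{K^{j-2}(j-K)}{j!\,(j-1/K)} .$$
If $K\le2$, all terms are nonnegative and the sum is positive.

Otherwise write $K=3-x$ with $0\le x<1$. Then
$$a_2=-\frac{(1-x)(3-x)}{10-4x}\ge-\frac3{10}+\frac x4,\qquad a_3\ge\frac x8 .$$
For $j\ge4$ we have $a_j>0$, and Bernoulli's inequality gives
$$a_j\ge t_j\Big(1-\frac{(j-2)x}3\Big),\qquad t_j=\frac{3^{j-2}(j-3)}{j!\,(j-1/3)} .$$
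The numbers $t_4,\dots,t_9$ are
$$\frac9{88},\quad\frac{27}{280},\quad\frac{81}{1360},\quad\frac{81}{2800},\quad\frac{243}{20608},\quad\frac{243}{58240}.$$
They satisfy $\sum_{j=4}^9t_j>0.303$ and $\sum_{j=4}^9(j-2)t_j<1$. Therefore
$$\frac{J_n}K>0.003+\Big(\frac14+\frac18-\frac13\Big)x>0 .$$
This proves admissibility in all the cases listed in §1. ∎
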